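# On Hooley's Delta function and cubic forms in six variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a nonsingular ternary cubic form with integer coefficients. We prove that the equation $x_1x_2x_3=F(y_1,y_2,y_3)\neq0$ has $c_FX^3+O(X^3(\log X)^{-\delta})$ integer solutions in $[-X,X]^6$, where $c_F>0$ is the product of the local densities and $\delta>0$ is absolute. We obtain the same result for $x_1Q(x_2,x_3)=F(y_1,y_2,y_3)$, where $Q$ is positive definite of fundamental discriminant. These equations lie at the square-root barrier of the circle method, and the results are unconditional. They include the case $F=y_1^3+y_2^3+y_3^3$. The proof combines a bilinear level of distribution for the values of $F$ with an estimate for an oscillating Delta function.

**Contents.** 1. Introduction. 2. Preliminary lemmas. 3. Estimation of $\Delta(m,\boldsymbol\chi,\psi,u)$. 4. Estimation of the bilinear remainder. 5. Proof of Theorem 1.1. 6. Proof of Theorem 1.2.

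## 1 Introduction

### 1.1 Notation and statement of the theorems

The concentration of the divisors of an integer is measured by Hooley's function [Ho1]
$$\Delta(n):=\max_{u\in\mathbb R}\#\{d\mid n:\ e^u<d\le e^{u+1}\}.$$
It is small on average: by [HT, Theorem 70],
$$\sum_{n\le x}\frac{\Delta(n)}n\le(\log x)^{1+o(1)}.\tag{1.1}$$
La Bretèche and Tenenbaum [BT1] weighted the divisors by a Dirichlet character. Lartaux [L1] treated pairs $d_1d_2\mid n$ weighted by two characters.

In a divisor sum over the values of a form, such estimates control the moduli lying just beyond the level of distribution. They are used in this way by Daniel [Da] for quartic forms, in [BT2] for Châtelet surfaces, and in [L2] for the convolution $1*\chi*\chi^2$ over a cubic form. In each case the form is binary, and the geometry of numbers gives the level $X^2$ when the variables have size $X$.

Here we take a nonsingular *ternary* cubic form $F\in\mathbb Z[y_1,y_2,y_3]$ and count the factorisations of its values into three integers of size at most $X$. This again requires moduli of size $X^2$, whereas Poisson summation alone reaches $X^{3/2}$.

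We write $|\cdot|$ for the supremum norm, $\mathscr L:=\log X$, and $\log_k$ for the iterated logarithm. Let $E\subset\mathbb P^2$ be the curve $F=0$, and put
$$\varrho(r):=r^{-3}\#\{\mathbf y \bmod r:\ r\mid F(\mathbf y)\}.$$
For a real Dirichlet character $\chi$, possibly the constant function $1$, define
$$\sigma_p(\chi):=\Big(1-\frac1p\Big)\Big(1-\frac{\chi(p)}p\Big)\sum_{\nu\ge0}(1*\chi)(p^\nu)\varrho(p^\nu),\qquad \mathfrak S(\chi):=\prod_p\sigma_p(\chi),$$
and let
$$\mathfrak I_j:=\int_{[-1,1]^3}\Big(\log^+\frac1{|F(\mathbf t)|}\Big)^j\,d\mathbf t\qquad(j=1,2).$$
By Lemma 2.1, these products and integrals converge absolutely and are positive. Finally, let $\delta:=10^{-4}$.

**Theorem 1.1.** *Let $F$ be a nonsingular integral ternary cubic form. Let $N(X)$ be the number of $(\mathbf x,\mathbf y)\in\mathbb Z^3\times\mathbb Z^3$ such that*
$$x_1x_2x_3=F(\mathbf y)\ne0,\qquad |\mathbf x|\le X,\quad|\mathbf y|\le X.$$
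*Then*
$$N(X)=2\,\mathfrak I_2\,\mathfrak S(1)\,X^3+O_F\big(X^3(\log X)^{-\delta}\big).$$

**Theorem 1.2.** *Let $F$ be as above. Let $Q$ be a positive definite integral binary quadratic form of fundamental discriminant $-q$, and let $\chi=\big(\frac{-q}{\cdot}\big)$. Let $N_Q(X)$ be the number of $(\mathbf x,\mathbf y)\in\mathbb Z^3\times\mathbb Z^3$ such that*
$$x_1Q(x_2,x_3)=F(\mathbf y)\neq0,\qquad |x_1|\le X,\quad Q(x_2,x_3)\le X^2,\quad|\mathbf y|\le X.$$
*Then*
$$N_Q(X)=\frac{2\pi}{\sqrt q}\,\mathfrak I_1\,\mathfrak S(\chi)\,X^3+O_{F,Q}\big(X^3(\log X)^{-\delta}\big).$$

**Remark 1.3.** These are the Hardy–Littlewood constants. The real densities are $2\mathfrak I_2$ and $2\pi\mathfrak I_1/\sqrt q$. At a prime $p$, the set where $v_p(Q)=\nu$ has measure $(1-1/p)(1-\chi(p)/p)(1*\chi)(p^\nu)p^{-\nu}$ in $\mathbb Z_p^2$. For such $(x_2,x_3)$ and $j\ge\nu$, the congruence $x_1Q\equiv F(\mathbf y)\pmod{p^j}$ holds with probability $p^{\nu-j}\varrho(p^\nu)$. Hence the $p$-adic density is $\sigma_p(\chi)$. The same computation applies to $Q=x_2x_3$ with $\chi=1$.

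For a cubic form in six variables, square-root cancellation on the minor arcs only matches the size $X^3$ of the main term. For diagonal forms, Hooley [Ho2] and Heath-Brown [HB2] obtained the upper bound $X^{3+\varepsilon}$ under the Riemann hypothesis for Hasse–Weil $L$-functions. Wang showed that a large sieve hypothesis also suffices [W1]. He obtained an asymptotic formula under the Riemann hypothesis, the Ratios Conjectures and further assumptions [W2].

Unconditional asymptotic formulae are known for some special cubic fourfolds. Besides toric examples, these include

- $x_1y_2y_3+x_2y_1y_3+x_3y_1y_2=0$, by Blomer, Brüdern and Salberger [BBS];
- $x^3=(y_1^2+\dots+y_4^2)z$, by Liu, Wu and Zhao [LWZ];
- the chordal cubic, by Derenthal [De];
- $x_1y_1^2+x_2y_2^2+x_3y_3^2=0$, by Browning, Munshi and Wang [BMW].

Each of these has a singular locus of positive dimension. The fourfolds in Theorems 1.1 and 1.2 have exactly three singular points, and the curve $E$ is arbitrary. To our knowledge, no asymptotic formula was known for any of them.

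The proofs have two steps. The first concerns the sums
$$\Delta(m,\boldsymbol\chi,\psi,u):=\sum_{d_1d_2=m}\chi_1(d_1)\chi_2(d_2)\psi(\log d_1-u),\tag{1.2}$$
where $\boldsymbol\chi=(\chi_1,\chi_2)$ is a pair of characters and $\psi$ is smooth. Theorem 3.1 shows that they are small on average over $m=|F(\mathbf y)/x_1|$, whether the oscillation comes from the characters or from $\psi$. This lets us move a divisor of size $X$ down to size $X\mathscr L^{-B}$ with a negligible change in the count.

The second step, Theorem 4.1, is a level of distribution for moduli $d_1d_2$ with $d_1\le X$ and $d_2\le X\mathscr L^{-B}$. It rests on a large sieve inequality for the number of points in which a line meets $E$ modulo $r$.

The method needs two factors of size at most $X$. It therefore does not evaluate the full sum of $\tau_3(F(\mathbf y))$, nor its analogue for the norm form of a cubic field.

### 1.2 Applications

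Let $V\subset\mathbb P^5$ be the fourfold $x_1x_2x_3=F(\mathbf y)$, and let $H$ be the usual height.

**Corollary 1.4.** *(i) The number of points of $V(\mathbb Q)$ with $x_1x_2x_3\ne0$ and height at most $X$ is*
$$\zeta(3)^{-1}\mathfrak I_2\,\mathfrak S(1)X^3+O(X^3\mathscr L^{-\delta}).$$
*(ii) The total number of integer solutions of $x_1x_2x_3=F(\mathbf y)$ in $[-X,X]^6$ is*
$$\Big(2\mathfrak I_2\,\mathfrak S(1)+24\sum_{P\in E(\mathbb Q)}\frac1{H(P)}\Big)X^3+O(X^3\mathscr L^{-\delta}).$$

*Proof.* Part (i) follows from Theorem 1.1 by Möbius inversion. For (ii), there are $12X^2+O(X)$ vectors $\mathbf x$ with $x_1x_2x_3=0$. There are $2X\sum_P1/H(P)+O(\mathscr L^{O(1)})$ vectors $\mathbf y$ with $F(\mathbf y)=0$, by Néron's bound recalled in the proof of Lemma 2.1. ∎

Part (i) is the Manin–Peyre prediction for $V$ (see [Pe], [BaT]). In (ii), the second term comes from the rational planes in $V$. For the equation $x_1x_2x_3=y_1^3+y_2^3+y_3^3$ it equals $72X^3$.

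## 2 Preliminary lemmas

Throughout, $X$ is large. Implied constants may depend on $F$, on $Q$, on the characters, and on the fixed parameters $A,A_0,A_1,B$. The exponents written $O(1)$ do not depend on these parameters. Divisors are positive, and $\tau$ and $\tau_3$ are extended evenly to negative integers. We write $P^+(n)$ and $P^-(n)$ for the largest and smallest prime factors of $n$, and $\mathbf e(t):=e^{2\pi it}$.

Fix $p_0\ge3$ exceeding $q$ and every prime modulo which $F$ is singular. Call the primes $p\le p_0$ *bad*. An integer is *good* if it is squarefree and has no bad prime factor. Put
$$r^\flat:=\prod_{\substack{p^\nu\|r\\ \nu\ge2\text{ or }p\le p_0}}p^\nu,$$
so that $r/r^\flat$ is good. We call $r$ *singular* if $r=r^\flat$. There are $O(\sqrt R)$ singular integers up to $R$.

### 2.1 Local densities and exceptional sets

**Lemma 2.1.** *Let $Y\ge1$.*

*(i) The function $\varrho$ is multiplicative, $\varrho(p)=1/p+O(p^{-3/2})$, and $\varrho(p^\nu)\ll\nu p^{-\nu}$ for $\nu\geq 1$.*

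*(ii) There are $O(Y)$ vectors $|\mathbf y|\le Y$ with $F(\mathbf y)=0$.*

*(iii) For fixed $j$, $\ \sum_{|\mathbf y|\le Y,\,F(\mathbf y)\ne0}\tau(F(\mathbf y))^j\ll_j Y^3(\log 2Y)^{O_j(1)}$.*

*(iv) For $0<\eta\le1$, the region $|\mathbf y|\le Y$, $|F(\mathbf y)|\le\eta Y^3$ has volume $O(\eta^{1/3}Y^3)$ and contains $O(\eta^{1/3}Y^3+Y^2)$ integer points.*

*(v) For $p_0<p\le Y$, there are $O(Y^3/p^2+Y^2)$ vectors $|\mathbf y|\le Y$ with $p^2\mid F(\mathbf y)$.*

*Proof.* (i) For $p>p_0$ we have $p^3\varrho(p)=1+(p-1)\#E(\mathbb F_p)$, and Hasse's bound applies. Since $F$ is nonsingular, Hensel's lemma shows that the solutions modulo $p^\nu$ with $p\nmid\mathbf y$ have density $O(p^{-\nu})$, uniformly in $p$. Those with $p\mid \mathbf y$ have density $p^{-3}\varrho(p^{\max(\nu-3,0)})$. We conclude by induction.

(ii) By Néron's theorem [Se, §4.5], $E$ has $O((\log 2Y)^{O(1)})$ rational points of height at most $Y$. Hence $\sum_P1/H(P)$ converges.

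(iii) Use the inequality $\tau(n)^j\ll_j\sum_{d\mid n,\,d\le n^{1/3}}\tau(d)^{O_j(1)}$ of van der Corput and Landreau [La], together with (i).

(iv) After a unimodular substitution, the coefficient of $y_1^3$ is nonzero. For fixed $y_2,y_3$, the variable $y_1$ then lies within $O(\eta^{1/3}Y)$ of one of three complex roots.

(v) There are $O(Y^3/p^3)$ vectors divisible by $p$. The others lie in $O(p^2)$ classes $\mathbf a \bmod p$ with $p\nmid\nabla F(\mathbf a)$. In such a class $\mathbf y=\mathbf a+p\mathbf v$, where $|\mathbf v|\ll Y/p$ and $\mathbf v$ satisfies a nontrivial linear congruence modulo $p$. This leaves $O((Y/p)^2(1+Y/p^2))$ choices. ∎

By (iii) and the Cauchy–Schwarz inequality, any set $\mathcal E$ of $O(\eta X^3)$ vectors $|\mathbf y|\le X$ satisfies
$$\sum_{\mathbf y\in\mathcal E,\ F(\mathbf y)\ne0}\tau_3(F(\mathbf y))\ll\eta^{1/2}X^3\mathscr L^{O(1)}.\tag{2.1}$$
By (i) we have $\tau(r)\varrho(r)\ll r^{-3/4}$, so that
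$$\sum_{r>U^2,\ r\text{ singular}}\tau(r)\varrho(r)\ll U^{-1/2}\qquad(U\ge1).\tag{2.2}$$

**Lemma 2.2.** *Let $p_0\le U\le X^{1/4}$. There are $O(X^3U^{-1/2})$ vectors $|\mathbf y|\le X$ for which $F(\mathbf y)$ has a singular divisor $r>U^2$ with $P^+(r)\le X/U$.*

*Proof.* If $r$ has a prime factor $p>U$, then $p^2\mid F(\mathbf y)$. By Lemma 2.1(v), summed over $U<p\le X/U$, this happens for $O(X^3/U)$ vectors. Otherwise, removing one factor $p$ or $p^2$ at a time, we find a singular divisor of $r$ in $(U^2,U^4]$. As $U^4\le X$, the result follows from (2.2). ∎

For an interval $I$, put $\ell(I):=\int_Idt/t$.

**Lemma 2.3.** *Let $I,I'\subset[X^{1/2},X]$ be intervals, let $X^{1/2}\le D\le X$, and let $\chi,\chi'$ be real non-principal characters. Then*
$$\sum_{d\in I,\ d'\in I'}\varrho(dd')=\mathfrak S(1)\ell(I)\ell(I')+O(X^{-1/10}),\tag{2.3}$$
$$\sum_{d\in I,\ d'\le D}\chi(d')\varrho(dd')=\mathfrak S(\chi)L(1,\chi)\ell(I)+O(X^{-1/10}),\tag{2.4}$$
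$$\sum_{d\in I,\ d'\le D}\chi'(d)\chi(d')\varrho(dd')\ll X^{-1/10}.\tag{2.5}$$

*Proof.* Define $\gamma$ by $dd'\varrho(dd')=\sum_{f\mid d,\,f'\mid d'}\gamma(f,f')$. It is multiplicative as a function of two variables. Lemma 2.1(i) gives $\gamma(p,1)=\gamma(1,p)\ll p^{-1/2}$, and $\gamma(p^a,p^b)\ll a+b$ for $a+b\ge2$. Therefore
$$\sum_{f,f'}\frac{|\gamma(f,f')|}{(ff')^{3/4}}<\infty,\qquad\sum_{f,f'}\frac{\gamma(f,f')\chi(f')}{ff'}=\mathfrak S(\chi),$$
and the second formula also holds with $1$ in place of $\chi$. The three sums
$$\sum_{d\in I,\ f\mid d}\frac1d,\qquad\sum_{d\le D,\ f\mid d}\frac{\chi(d)}d,\qquad\sum_{d\in I,\ f\mid d}\frac{\chi'(d)}d$$
equal $\ell(I)/f$, $\chi(f)L(1,\chi)/f$ and $0$ respectively, with an error $\ll\min(\mathscr L/f,X^{-1/2})\le\mathscr Lf^{-3/4}X^{-1/8}$. The three estimates follow. ∎

### 2.2 Exponential sums and the Poisson formula

For good $r$ and $\mathbf c\in\mathbb Z^3$, put
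$$g_r(\mathbf y):=\prod_{p\mid r}\big(1_{p\mid F(\mathbf y)}-\varrho(p)\big),\qquad \lambda_r(\mathbf c):=\frac1r\sum_{\mathbf y\bmod r}g_r(\mathbf y)\,\mathbf e\Big(\frac{\mathbf c\cdot\mathbf y}r\Big).$$
Then $g_r(h\mathbf y)=g_r(\mathbf y)$ for $(h,r)=1$, and
$$1_{r\mid F(\mathbf y)}=\sum_{d\mid r}\varrho(r/d)g_d(\mathbf y).\tag{2.6}$$

**Lemma 2.4.** *(i) The function $r\mapsto\lambda_r(\mathbf c)$ is real and multiplicative, and $|\lambda_r(\mathbf c)|\le3^{\omega(r)}$. For every integer $h$,*
$$\lambda_r(h\mathbf c)=1_{(h,r)=1}\,\lambda_r(\mathbf c).\tag{2.7}$$
*(ii) If $w\in C_c^\infty(\mathbb R^3)$, $r$ is good and $(k,r)=1$, then*
$$\sum_{\mathbf y\equiv\mathbf a\,(\mathrm{mod}\ k)}w\Big(\frac{\mathbf y}X\Big)g_r(\mathbf y)=\frac{X^3}{k^3r^2}\sum_{\mathbf c\in\mathbb Z^3}\lambda_r(\mathbf c)\,\mathbf e\Big(\frac{\bar r\,\mathbf a\cdot\mathbf c}k\Big)\widehat w\Big(\frac{X\mathbf c}{kr}\Big).\tag{2.8}$$
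*(iii) For fixed $w$ and $\varepsilon>0$, and every $r\ge1$,*
$$\sum_{\mathbf y:\ r\mid F(\mathbf y)}w(\mathbf y/X)=\varrho(r)\widehat w(\mathbf 0)X^3+O\big((r^\flat)^3r^{1+\varepsilon}\big).\tag{2.9}$$

*Proof.* The function $g_p$ has mean zero, so $\lambda_p(\mathbf c)=0$ if $p\mid\mathbf c$. Otherwise, summing along each line through the origin gives
$$\lambda_p(\mathbf c)=\#\{P\in E(\mathbb F_p):\mathbf c\cdot P=0\}-\frac{\#E(\mathbb F_p)-1}p\in[-3,3].$$
This is unchanged when $\mathbf c$ is multiplied by a unit modulo $p$. The Chinese remainder theorem now gives (i). Part (ii) is Poisson summation modulo $kr$.

For (iii), split $\mathbf y$ into classes modulo $r^\flat$, expand the condition modulo $r/r^\flat$ by (2.6), and apply (2.8). The nonzero frequencies are bounded using (i) and the estimate $\sum_{\mathbf c\ne\mathbf 0}|\widehat w(\mathbf c/C)|\ll C^3$, which holds for all $C>0$. ∎

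### 2.3 An upper bound of Shiu type

Put
$$K:=\mathscr L^{A_0},\qquad s:=\frac{\log_2X}{\sqrt{\log_3X}},\qquad z:=X^{1/s}.$$
Let $\mathcal Y$ be the set of integer vectors $|\mathbf y|\le X$ such that

- (Y1) $|F(\mathbf y)|\ge X^3/K$;
- (Y2) $\tau(F(\mathbf y))\le K$;
- (Y3) $F(\mathbf y)$ has no singular divisor $r>K^2$ with $P^+(r)\le X/K$;
- (Y4) $F(\mathbf y)$ has no divisor $r>X^{1/10}$ with $P^+(r)\le z$.

By (Y3), if $\mathbf y\in\mathcal Y$ and $K<p\le z$, then $p^2\nmid F(\mathbf y)$.

**Lemma 2.5.** *If $A_0$ is large enough, then*
$$\sum_{\substack{|\mathbf y|\le X,\ \mathbf y\notin\mathcal Y\\F(\mathbf y)\ne0}}\tau_3(F(\mathbf y))\ll X^3\mathscr L^{-1}.$$

*Proof.* By Lemmas 2.1 and 2.2, each of (Y1), (Y2), (Y3) fails for $O(X^3K^{-1/3})$ vectors.

If (Y4) fails, the divisor $r$ may be chosen in $(X^{1/10},X^{1/10}z]$. Put $\sigma:=(\log s)/(2\log z)$. By convexity, $p^\sigma\le1+\sqrt s\,(\log p)/\log z$ for $p\le z$. The number of vectors concerned is therefore
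$$\ll X^{3-\sigma/10}\prod_{p\le z}\sum_{\nu\ge0}\varrho(p^\nu)p^{\nu\sigma}\ll X^3\mathscr L\exp\Big(-\frac{s\log s}{20}+O(\sqrt s)\Big)\ll \frac{X^3}K.$$
Now apply (2.1). ∎

We fix such an $A_0$. Let $\mathcal M$ be the set of $m\le X$ with $P^+(m)\le z$ and $p^2\nmid m$ for all $p>K$. The next lemma is a weak form, sufficient here, of the bounds of Shiu [Sh] and of Nair and Tenenbaum [NT].

**Lemma 2.6.** *Let $G\ge0$ be an arithmetic function such that $G(mn)\le\tau(n)G(m)$ whenever $P^+(m)\le z<P^-(n)$. Uniformly in $G$ and in $d\le X^{11/10}$,*
$$\sum_{\mathbf y\in\mathcal Y,\ d\mid F(\mathbf y)}G\Big(\frac{|F(\mathbf y)|}d\Big)\le\frac{X^3\mathscr L^{-1+o(1)}}d\sum_{m\in\mathcal M}\frac{G(m)}m.$$

*Proof.* Write $|F(\mathbf y)|=dmn$ with $P^+(m)\le z<P^-(n)$. Then $m\in\mathcal M$, $m\le X^{1/10}$, and $\tau(n)\le2^{O(s)}=\mathscr L^{o(1)}$. Taking $r=dm$, it suffices to prove that for $r\le X^{6/5}$,
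$$\#\{\mathbf y\in\mathcal Y:\ r\mid F(\mathbf y),\ P^-(|F(\mathbf y)|/r)>z\}\le X^3\mathscr L^{-1+o(1)}/r.\tag{2.10}$$

We may assume that this set is not empty. Then $r^\flat\le K^2$ by (Y3), because $P^+(r^\flat)\le X^{3/5}$. Also $\omega(r)\ll\log\mathscr L$ by (Y2). Hence
$$r\varrho(r)\le\tau(r^\flat)^{O(1)}\exp\Big(O\Big(\sum_{p\mid r}p^{-1/2}\Big)\Big)=\mathscr L^{o(1)}.$$

Fix a smooth compactly supported majorant $w\ge0$ of the indicator function of $[-1,1]^3$. Sift the weighted values $F(\mathbf y)$ with $r\mid F(\mathbf y)$ by the primes $p\in(p_0,z]$ not dividing $r$. Selberg's upper bound sieve of level $z^2$, with (2.9), bounds the left side of (2.10) by
$$\ll\varrho(r)X^3\frac r{\varphi(r)\log z}+X^{5/4}.$$
Since $X^3/r\ge X^{9/5}$ and $\log z=\mathscr L^{1-o(1)}$, this proves (2.10). ∎

## 3 Estimation of $\Delta(m,\boldsymbol\chi,\psi,u)$

Let $\psi$ be smooth and supported in $[-1,1]$, and put $\|\psi\|:=\max_{0\le j\le3}\|\psi^{(j)}\|_\infty$. We say that $(\boldsymbol\chi,\psi)$ *oscillates* if either $\chi_1\overline{\chi_2}$ is non-principal, or $\chi_1=\chi_2=1$ and $\int\psi=0$. This section proves the following result.

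**Theorem 3.1.** *Let $A>0$ and $\mathcal I:=[X\mathscr L^{-A},X\mathscr L^A]$. If $(\boldsymbol\chi,\psi)$ oscillates, then, uniformly in $\psi$,*
$$\sum_{\mathbf y\in\mathcal Y}\ \sum_{\substack{d\mid F(\mathbf y)\\ d\in\mathcal I}}\ \sup_{e^u\in\mathcal I}\Big|\Delta\Big(\frac{|F(\mathbf y)|}d,\boldsymbol\chi,\psi,u\Big)\Big|\ll\|\psi\|X^3\mathscr L^{-1/1000}.$$

Define $T$, $J$ and $t_j$ by
$$\log T:=\mathscr L^{1/5},\qquad J:=\Big\lfloor\frac{63\log\mathscr L}{64\log2}\Big\rfloor,\qquad\log t_j:=\max(2^{J-j},\log T)\quad(1\le j\le J).$$
Let $\omega_j(m)$ be the number of primes in $(t_j,z]$ dividing $m$. We call $m$ *regular* if $\omega_j(m)\ge j$ for $1\le j\le J$.

For regular $m$, the primes up to $T$ will produce cancellation, and the larger primes will spread the divisors evenly. The irregular $m$ will be too rare to matter.

### 3.1 The small prime factors

Put
$$\Lambda(a):=\sum_{n\in\mathbb Z}\ \sup_{n\le v\le n+1}|\Delta(a,\boldsymbol\chi,\psi,v)|.$$

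**Lemma 3.2.** *If $(\boldsymbol\chi,\psi)$ oscillates, then*
$$\sum_{P^+(a)\le T}\frac{\Lambda(a)}a\ll\|\psi\|(\log T)^{1/2+\sqrt2}.$$

*Proof.* The function $f(v):=\Delta(a,\boldsymbol\chi,\psi,v)$ is supported in $[-1,\log a+1]$, and $\Lambda(a)\le\int(|f|+|f'|)$. Put
$$\tau(a,\vartheta):=\sum_{d_1d_2=a}\chi_1(d_1)\chi_2(d_2)d_1^{i\vartheta},\qquad\widetilde\psi(\vartheta):=\int\psi(v)e^{-i\vartheta v}\,dv.$$
The Cauchy–Schwarz inequality and Parseval's formula give
$$\Lambda(a)^2\ll(\log 2a)\,W(a),\qquad W(a):=\int_{\mathbb R}(1+\vartheta^2)|\widetilde\psi(\vartheta)|^2|\tau(a,\vartheta)|^2\,d\vartheta.$$

For all but finitely many $p$, we have $|\tau(p,\vartheta)|^2=2+2\,\mathrm{Re}\big(\chi_1\overline{\chi_2}(p)p^{i\vartheta}\big)$. Comparing Euler products,
$$\sum_{P^+(a)\le T}\frac{2^{-\omega(a)/2}|\tau(a,\vartheta)|^2}a\ll(\log T)^{\sqrt2}\,\Big|L\Big(1+\frac1{\log T}-i\vartheta,\chi_1\overline{\chi_2}\Big)\Big|^{\sqrt2}.$$
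The $L$-value is $\ll\log(2+|\vartheta|)+1/|\vartheta|$. The term $1/|\vartheta|$ is needed only when $\chi_1=\chi_2=1$, and in that case $\widetilde\psi(\vartheta)\ll\|\psi\||\vartheta|$. In both cases $\widetilde\psi(\vartheta)\ll\|\psi\|(1+|\vartheta|)^{-3}$. Hence
$$\sum_{P^+(a)\le T}\frac{2^{-\omega(a)/2}W(a)}a\ll\|\psi\|^2(\log T)^{\sqrt2}.$$

On the other hand, the inequality $\log2a\ll a^{1/\log T}\log T$ gives
$$\sum_{P^+(a)\le T}\frac{2^{\omega(a)/2}\log 2a}a\ll(\log T)^{1+\sqrt2}.$$
The lemma follows from these two bounds by the Cauchy–Schwarz inequality. ∎

### 3.2 The large prime factors

Let $\mathcal B$ be the set of regular squarefree integers whose prime factors all lie in $(T,z]$. In the next proof, tuples of divisors are sorted by a flag of subspaces, as in the work of Ford, Green and Koukoulopoulos [FGK].

**Lemma 3.3.** *For each fixed integer $k\ge2$,*
$$\sum_{b\in\mathcal B}\frac{\Delta(b)}b\ll_k(\log\mathscr L)\,2^{-J(1-1/k)}\Big(\frac{\mathscr L}{\log T}\Big)^2.$$

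*Proof.* Put $\beta:=\sum_{T<p\le z}1/p$, so that $e^\beta\ll\mathscr L/\log T$. Let $M(b)$ be the number of $k$-tuples of divisors of $b$ with $|\log(d_i/d_1)|\le1$ for all $i$. Then $\Delta(b)^k\le M(b)$ and $\sum_{b\in\mathcal B}\tau(b)/b\le e^{2\beta}$. By Hölder's inequality, it suffices to prove
$$\sum_{b\in\mathcal B}\frac{M(b)}{\tau(b)^{k-1}b}\ll_k2^{-J(k-1)}\beta^ke^{2\beta}.\tag{3.1}$$

Write $b=p_1\cdots p_n$ with $p_1>\dots>p_n$. Regularity gives $n\ge J$ and $\log p_j\ge2^{J-j}$ for every $j\le n$. A tuple counted by $M(b)$ corresponds to vectors $\epsilon_1,\dots,\epsilon_n\in\{0,1\}^k$ with
$$\sum_{j\le n}\epsilon_j\log p_j\in V_0+[-1,1]^k,\qquad V_0:=\mathbb R\cdot(1,\dots,1).\tag{3.2}$$
Let $V_j:=V_{j-1}+\mathbb R\epsilon_j$. Let $j_1<\dots<j_\nu$ be the indices at which the dimension increases, so that $\nu\le k-1$.

A subspace of dimension $t$ contains at most $2^t$ points of $\{0,1\}^k$. So, for given $n$ and $j_1,\dots,j_\nu$, the number of sequences $(\epsilon_j)$ is
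$$\ll_k2^{\,n+\sum_{i\le\nu}(n-j_i)}.$$

Fix such a sequence, and fix the primes $p_j$ with $j\notin\{j_1,\dots,j_\nu\}$. The vectors $\epsilon_{j_i}$ are linearly independent modulo $V_0$. Hence (3.2) confines each $\log p_{j_i}$ to an interval of length $O_k(1)$. Since $\log p_{j_i}\ge2^{J-j_i}$, Chebyshev's estimate shows that the sum of $1/p_{j_i}$ over its possible values is $\ll_k2^{j_i-J}$.

The other $n-\nu$ primes are in decreasing order, so they contribute at most $\beta^{n-\nu}/(n-\nu)!$. The left side of (3.1) is therefore
$$\ll_k\sum_{\nu\le k-1}\ \sum_{n\ge J}n^\nu\,2^{-n(k-1-\nu)-J\nu}\,\frac{2^n\beta^{n-\nu}}{(n-\nu)!}.$$
As $n\ge J$, we have $2^{-n(k-1-\nu)-J\nu}\le2^{-J(k-1)}$. This proves (3.1). ∎

### 3.3 Proof of Theorem 3.1

We split the sum according to whether $m:=|F(\mathbf y)|/d$ is regular.

*Regular $m$.* Put $G(m):=\sup_{u\in\mathbb R}|\Delta(m,\boldsymbol\chi,\psi,u)|$ if $m$ is regular, and $G(m):=0$ otherwise. For coprime $a,b$ we have
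$$\Delta(ab,\boldsymbol\chi,\psi,u)=\sum_{b_1b_2=b}\chi_1(b_1)\chi_2(b_2)\,\Delta(a,\boldsymbol\chi,\psi,u-\log b_1).$$
Regularity does not depend on the prime factors exceeding $z$, so $G$ satisfies the hypothesis of Lemma 2.6.

A regular element of $\mathcal M$ can be written $ab$ with $P^+(a)\le T$ and $b\in\mathcal B$. The same identity gives $G(ab)\le\Lambda(a)\Delta(b)$. By Lemma 3.2, and Lemma 3.3 with $k=10^4$,
$$\sum_{m\in\mathcal M}\frac{G(m)}m\ll\|\psi\|\,\mathscr L^{1+\frac1{64}+10^{-4}-\frac15(\frac32-\sqrt2)+o(1)}\ll\|\psi\|\,\mathscr L^{1-1/800}.$$
Since $\sum_{d\in\mathcal I}1/d\ll\log\mathscr L$, Lemma 2.6 shows that the regular $m$ contribute $\ll\|\psi\|X^3\mathscr L^{-1/800+o(1)}$.

*Irregular $m$.* Their contribution is at most $\|\psi\|$ times the number of factorisations
$$|F(\mathbf y)|=d\,d_1d_2,\qquad\mathbf y\in\mathcal Y,\qquad d_1d_2\text{ irregular},$$
in which all three factors lie in $\mathcal I':=[X\mathscr L^{-A'},X\mathscr L^{A'}]$. Here $A':=2A+A_0+1$, and the bound for $d_2$ uses (Y1).

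By (Y3), $\omega_j(d_1d_2)=\omega_j(d_1)+\omega_j(d_2)$. So one of $d_1,d_2$, say $f$, satisfies $\omega_j(f)<j/2$ for some $j\le J$. Given $f$ and $\mathbf y$, the number of choices for $d$ is $\ll(\log\mathscr L)\,\Delta(|F(\mathbf y)|/f)$. We now apply Lemma 2.6 with $G=\Delta$ and with $f$ as the modulus. By (1.1), the number of factorisations is at most
$$X^3\mathscr L^{o(1)}\sum_{j\le J}\ \sum_{\substack{f\in\mathcal I'\\\omega_j(f)<j/2}}\frac1f.\tag{3.3}$$

Put $\ell_j:=\log(\log z/\log t_j)$. The standard bound for nonnegative multiplicative functions [HT, Theorem 01] gives
$$\sum_{f\le D}(9/10)^{\omega_j(f)}\ll De^{-\ell_j/10}\qquad(D\ge z).$$
Moreover $\frac1{64}\log\mathscr L+j\log2\le\log\mathscr L$, so
$$\ell_j+o(\log\mathscr L)\ge\min\Big(\frac{\log\mathscr L}{64}+j\log2,\ \frac45\log\mathscr L\Big)\ge\frac45\Big(\frac{\log\mathscr L}{64}+j\log2\Big).$$
The inner sum in (3.3) is therefore at most
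$$\mathscr L^{-1/800+o(1)}\big((10/9)^{1/2}\,2^{-2/25}\big)^j.$$
We have $\frac12\log\frac{10}9<0.053<0.055<\frac2{25}\log2$. Hence (3.3) is at most $X^3\mathscr L^{-1/800+o(1)}$. ∎

## 4 Estimation of the bilinear remainder

Let $\mathcal C\subset[-X,X]^3$ be a product of three intervals. For $\mathbf a\in\mathbb Z^3$ and $(d,k)=1$, put
$$\mathcal R(d):=\#\{\mathbf y\in\mathcal C\cap\mathbb Z^3:\ \mathbf y\equiv\mathbf a\ (\mathrm{mod}\ k),\ d\mid F(\mathbf y),\ F(\mathbf y)\ne0\}-\frac{\varrho(d)}{k^3}\operatorname{vol}\mathcal C.$$

**Theorem 4.1.** *For every $A>0$ there is $B>0$ with the following property. Let $k\le\mathscr L^A$ have only bad prime factors, and let $|\alpha_d|,|\beta_d|\le1$. Then, uniformly in $\mathcal C$, $\mathbf a$, $k$ and the coefficients,*
$$\sum_{\substack{d_1\le X,\ d_2\le X\mathscr L^{-B}\\(d_1d_2,k)=1}}\alpha_{d_1}\beta_{d_2}\mathcal R(d_1d_2)\ll X^3\mathscr L^{-A}.$$

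### 4.1 A large sieve inequality

**Proposition 4.2.** *Let $1\le R\le2X$ and $C>0$. Let $|\alpha_r|\le1$, with $\alpha_r$ supported on good $r\le R$. Then*
$$\sum_{0<|\mathbf c|\le C}\Big|\sum_r\alpha_r\lambda_r(\mathbf c)\Big|^2\ll\mathscr L^{O(1)}RC(C+R)^2.$$

For $C\ge R$ we use Poisson summation, as Heath-Brown does for the quadratic large sieve [HB1]. Here the dual sum is a divisor sum and can be bounded directly. For $C<R$, the homogeneity (2.7) gains the factor $C/R$.

*Proof. The case $C\ge R$.* Fix a Schwartz function $\Phi\ge0$ with $\Phi\ge1$ on $[-1,1]^3$ and $\widehat\Phi$ supported in $[-1,1]^3$. Insert the weight $\Phi(\mathbf c/C)$, sum over all $\mathbf c$, and expand the square.

Write the two moduli as $dr_1$ and $dr_2$, where $d$ is their greatest common divisor, and put $n:=r_1r_2$. Then $dn$ is good, and
$$\sum_{\mathbf c}\Phi\Big(\frac{\mathbf c}C\Big)\lambda_d(\mathbf c)^2\lambda_n(\mathbf c)=\frac{C^3}{(dn)^3}\sum_{\mathbf y}\widehat\Phi\Big(\frac{C\mathbf y}{dn}\Big)\sum_{\mathbf c\bmod dn}\lambda_d(\mathbf c)^2\lambda_n(\mathbf c)\,\mathbf e\Big(\frac{\mathbf c\cdot\mathbf y}{dn}\Big).$$
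The complete sum splits into a factor modulo $d$ and a factor modulo $n$. The first is at most $9^{\omega(d)}d^3$ in absolute value. The second equals $n^2g_n(\mathbf y)$, by Fourier inversion and homogeneity.

For a given $d$, the terms with $N/2<n\le N$, where $N\le R^2/d^2$, therefore contribute
$$\ll\frac{9^{\omega(d)}C^3}N\sum_{|\mathbf y|\le dN/C}\ \sum_{\substack{n\le N\\n\text{ good}}}\tau(n)|g_n(\mathbf y)|.\tag{4.1}$$
If $F(\mathbf y)\ne0$, the inner sum is at most
$$3^{\omega(|F(\mathbf y)|)}\prod_{p\le N}(1+2\varrho(p))\ll\tau(F(\mathbf y))^2\mathscr L^2.$$
If $F(\mathbf y)=0$, it is $O(N\mathscr L)$, and there are $O(1+dN/C)$ such $\mathbf y$. By Lemma 2.1(iii), the expression (4.1) is
$$\ll\mathscr L^{O(1)}9^{\omega(d)}\big(d^3N^2+C^3+C^2dN\big)\ll\mathscr L^{O(1)}9^{\omega(d)}\Big(\frac{R^4}d+C^3+\frac{C^2R^2}d\Big).$$
Summing over $d\le R$ and over dyadic $N$ gives $\mathscr L^{O(1)}RC^3$.

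*The case $1\le C<R$.* We first restrict the sum to primitive $\mathbf c$. Put $Z:=R/C$ and $\nu(r):=\#\{h\le Z:(h,r)=1\}$. Then
$$\nu(r)\ge\max(1,\pi(Z)-\omega(r))\gg Z\mathscr L^{-2}.$$
By (2.7),
$$\sum_r\alpha_r\lambda_r(\mathbf c)=\sum_{h\le Z}S(h\mathbf c),\qquad S(\mathbf c):=\sum_r\frac{\alpha_r}{\nu(r)}\lambda_r(\mathbf c).$$
For primitive $\mathbf c$ and $h\geq1$, the vectors $h\mathbf c$ are distinct. The Cauchy–Schwarz inequality and the first case give
$$\sum_{\substack{|\mathbf c|\le C\\\mathbf c\text{ primitive}}}\Big|\sum_r\alpha_r\lambda_r(\mathbf c)\Big|^2\le Z\sum_{0<|\mathbf c|\le R}|S(\mathbf c)|^2\ll\mathscr L^{O(1)}\frac{R^4}Z=\mathscr L^{O(1)}CR^3.$$

A general nonzero vector is $j\mathbf c$ with $\mathbf c$ primitive. By (2.7), we may apply the last bound with $C/j$ in place of $C$ and with coefficients $\alpha_r1_{(r,j)=1}$. Summing over $j\le C$ costs a factor $O(\mathscr L)$. ∎

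### 4.2 Proof of Theorem 4.1

*Step 1: the functions $g_r$.* Let $U\ge\mathscr L$ and $l\le U$. Let $w$ be smooth and supported in $[-1,1]^3$, with derivatives of order $j\le6$ bounded by $O(U^j)$. For $1\le R_1,R_2\le X$, consider
$$\mathcal T:=\sum_{r_1,r_2}\alpha_{r_1}\beta_{r_2}\Big(\sum_{\mathbf y\equiv\mathbf a\,(\mathrm{mod}\ l)}w(\mathbf y/X)g_{r_1r_2}(\mathbf y)-1_{r_1r_2=1}\frac{\widehat w(\mathbf 0)X^3}{l^3}\Big),$$
where $R_i\le r_i<2R_i$ and $r_1r_2$ is good and prime to $l$. We claim that
$$\mathcal T\ll U^{O(1)}X^2(R_1R_2)^{1/2}.\tag{4.2}$$

Apply (2.8); only the terms $\mathbf c\ne\mathbf 0$ remain. Fix the classes of $r_1$ and $r_2$ modulo $l$, at the cost of a factor $l^2$. The additive character in (2.8) then depends only on $\mathbf c$.

Put $C_0:=R_1R_2/X$, so that $C_0\le\min(R_1,R_2)$, and put $t:=r_1r_2/(R_1R_2)\in[1,4]$. Multiply by a fixed function in $C_c^\infty(0,\infty)$ equal to $1$ on $[1,4]$, and use Mellin inversion. For $t\in[1,4]$ this gives
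$$t^{-2}\,\widehat w\Big(\frac{\mathbf c}{lC_0t}\Big)=\int_{\mathbb R}\Gamma_{\mathbf c}(\vartheta)t^{i\vartheta}\,d\vartheta,\qquad\Gamma_{\mathbf c}(\vartheta)\ll\frac{U^{O(1)}}{(1+\vartheta^2)(1+|\mathbf c|/C_0)^4}.$$

Next detect the condition $(r_1,r_2)=1$ by $\sum_{n\mid(r_1,r_2)}\mu(n)$. By Lemma 2.4(i),
$$\mathcal T\ll\frac{U^{O(1)}X^3}{(R_1R_2)^2}\sum_{n\le2\min(R_1,R_2)}9^{\omega(n)}\sup\sum_{\mathbf c\ne\mathbf 0}\frac{|S_1(\mathbf c)S_2(\mathbf c)|}{(1+|\mathbf c|/C_0)^4}.$$
The supremum is over all sums $S_i(\mathbf c)=\sum_{r\le2R_i/n}\alpha_r^{(i)}\lambda_r(\mathbf c)$ with coefficients bounded by $1$.

By the Cauchy–Schwarz inequality and Proposition 4.2, for $j\ge0$,
$$\sum_{0<|\mathbf c|\le2^jC_0}|S_1(\mathbf c)S_2(\mathbf c)|\ll\mathscr L^{O(1)}\,\frac{2^{3j}}n\,C_0(R_1R_2)^{3/2}.$$
Summing over $j$ with the weight $2^{-4j}$, and then over $n$, proves (4.2).

*Step 2: good moduli.* Suppose that $d_1d_2$ is good and prime to $l$. By (2.6),
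$$1_{d_1d_2\mid F(\mathbf y)}=\sum_{r_1s_1=d_1,\ r_2s_2=d_2}\varrho(s_1)\varrho(s_2)\,g_{r_1r_2}(\mathbf y).$$
For fixed $s_1,s_2$, the conditions $(r_i,s_1s_2)=1$ can be absorbed into the coefficients. We apply (4.2) in dyadic ranges and use $\sum_{n\le X}\varrho(n)\ll\mathscr L$. Summing over such pairs with $d_1\le X$ and $d_2\le X\mathscr L^{-B}$, we obtain
$$\sum_{d_1,d_2}\alpha_{d_1}\beta_{d_2}\Big(\sum_{\substack{\mathbf y\equiv\mathbf a\,(\mathrm{mod}\ l)\\d_1d_2\mid F(\mathbf y)}}w(\mathbf y/X)-\frac{\varrho(d_1d_2)\widehat w(\mathbf 0)X^3}{l^3}\Big)\ll U^{O(1)}X^3\mathscr L^{-B/2}.\tag{4.3}$$

*Step 3: the general case.* Let $K_1:=\mathscr L^{A_1}$, where $B\ge A_1\ge A+1$. We make three modifications to the sum in Theorem 4.1.

First, we replace the indicator function of $\mathcal C$ by a smooth nonnegative minorant $w(\mathbf y/X)$. We choose it to differ from the indicator only within $X/K_1$ of the boundary, with the derivatives of $w$ of order $j$ bounded by $O(K_1^j)$. By (2.1), and since $\sum_{d_1,d_2\le X}\varrho(d_1d_2)\ll\mathscr L^2$, the error is $\ll X^3K_1^{-1/2}\mathscr L^{O(1)}$.

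Second, we write $d_i=f_id_i'$, where $f_1f_2=(d_1d_2)^\flat$ and $d_1'd_2'$ is good and prime to $f_1f_2$. A prime factor $p$ of $f_1f_2$ is bad, or divides $d_2$, or satisfies $p^2\mid d_1$. In each case $p\le X/K_1$. By Lemma 2.2, (2.1) and (2.2), we may discard the terms with $f_1f_2>K_1^2$, with an error $\ll X^3K_1^{-1/4}\mathscr L^{O(1)}$.

Third, we drop the condition $F(\mathbf y)\ne0$. By Lemma 2.1(ii), the error is $\ll X^3\mathscr L^{-B}$.

For each remaining pair $(f_1,f_2)$, the conditions $\mathbf y\equiv\mathbf a\pmod k$ and $f_1f_2\mid F(\mathbf y)$ define $(f_1f_2)^3\varrho(f_1f_2)$ classes modulo $l:=kf_1f_2$. We apply (4.3) to $d_1',d_2'$ in each class, with $U=K_1^3$. The main terms add up to the required one, and the total error is
$$\ll X^3\big(K_1^{-1/4}\mathscr L^{O(1)}+K_1^{O(1)}\mathscr L^{-B/2}\big).$$
It remains to choose $A_1$, and then $B$, large enough. ∎

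## 5 Proof of Theorem 1.1

Put $\phi(\mathbf y):=\log(X^3/|F(\mathbf y)|)$. Partition $[-X,X]^3$ into $O(K^6)$ cubes of side at most $X/K^2$. Call a cube *admissible* if $|F|\ge X^3/K$ at one of its points.

The admissible cubes cover $\mathcal Y$. On each of them, $F$ has constant sign, $\phi\le\log K+1$, and $\phi$ varies by $O(1/K)$. By Lemma 2.1(iv),
$$\sum_{\mathcal C\text{ admissible}}\int_{\mathcal C}\max(\phi(\mathbf y),0)^j\,d\mathbf y=\mathfrak I_jX^3+O(X^3K^{-1/4})\qquad(j=1,2).\tag{5.1}$$

For an interval $I$, let $n(m;I):=\#\{d'\mid m:\log(d'/X)\in I\}$. Taking $d=|x_1|$ and $d'=|x_2|$, and counting the four choices of signs, we have
$$N(X)=4\sum_{\substack{|\mathbf y|\le X\\F(\mathbf y)\ne0}}\ \sum_{\substack{d\mid F(\mathbf y)\\Xe^{-\phi(\mathbf y)}\le d\le X}}n\Big(\frac{|F(\mathbf y)|}d;I_{\mathbf y,d}\Big),\qquad I_{\mathbf y,d}:=\Big[\log\frac Xd-\phi(\mathbf y),\,0\Big].\tag{5.2}$$
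By Lemma 2.5, restricting to $\mathbf y\in\mathcal Y$ changes this by $O(X^3/\mathscr L)$.

*Moving the interval.* Let $B$ be given by Theorem 4.1 for $A=6A_0+2$. Put
$$h:=B\log\mathscr L+1,\qquad\kappa:=\mathscr L^{-1/6000}.$$
Choose a smooth $\theta\ge0$, supported in $[-\kappa,\kappa]$, with $\int\theta=1$ and $\theta^{(j)}\ll\kappa^{-1-j}$ for $j\le4$. Put $\psi:=\theta'$ and $\boldsymbol\chi:=(1,1)$. Then $(\boldsymbol\chi,\psi)$ oscillates and $\|\psi\|\ll\kappa^{-5}$. Define
$$n_\theta(m;I):=\int_I\sum_{d'\mid m}\theta\big(\log(d'/X)-v\big)\,dv.$$

For $I=[a,b]$, write $I^\eta:=[a-\eta,b+\eta]$, which may be empty when $\eta<0$. Then
$$n(m;I^{-\kappa})\le n_\theta(m;I)\le n(m;I^\kappa).$$
The integrand in $n_\theta$ has derivative $-\Delta(m,\boldsymbol\chi,\psi,\mathscr L+v)$ with respect to $v$. For $\mathbf y\in\mathcal Y$, the intervals $I=I_{\mathbf y,d}$ lie in $[-\log K,0]$. Hence
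$$n_\theta(m;I^{\pm\kappa})-n_\theta(m;I^{\pm\kappa}-h)\ll\mathcal E(m):=(\log\mathscr L)^2\sup_{|v|\le\log K+h+1}|\Delta(m,\boldsymbol\chi,\psi,\mathscr L+v)|.$$
It follows that
$$n(m;I^{-2\kappa}-h)-O(\mathcal E(m))\le n(m;I)\le n(m;I^{2\kappa}-h)+O(\mathcal E(m)).\tag{5.3}$$
By Theorem 3.1, the terms $\mathcal E(m)$ contribute to (5.2)
$$\ll(\log\mathscr L)^2\kappa^{-5}X^3\mathscr L^{-1/1000}=\kappa(\log\mathscr L)^2X^3.$$

*Evaluating the shifted sums.* It remains to evaluate (5.2) with $I_{\mathbf y,d}^{\pm2\kappa}-h$ in place of $I_{\mathbf y,d}$. By Lemma 2.5, we may again let $\mathbf y$ run over all integer points of the admissible cubes.

Cut the range of $\log(d/X)$ into intervals of length $\kappa$. Together with the cubes, this gives $O(K^6\mathscr L)$ cells. On each cell, the endpoints of $I_{\mathbf y,d}$ vary by $O(\kappa)$.

For an upper bound, keep the cells meeting the region $d\ge Xe^{-\phi(\mathbf y)}$. On each of them, replace $I_{\mathbf y,d}^{2\kappa}$ by the smallest interval containing all these intervals. For a lower bound, keep the cells contained in that region, and replace $I_{\mathbf y,d}^{-2\kappa}$ by the intersection of these intervals.

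In each cell, $\mathbf y$, $d$ and $d'$ now range independently over a cube and two intervals, with $d\le X$ and $d'\le X\mathscr L^{-B}$. We apply Theorem 4.1 with $k=1$, followed by (2.3). The errors total $O(X^3/\mathscr L)$.

For $\phi\geq0$, the triangle $\{u\le0,\ u'\le0,\ u+u'\ge-\phi\}$ has area $\phi^2/2$. Both bounds therefore have the main term
$$4\,\mathfrak S(1)\sum_{\mathcal C\text{ admissible}}\int_{\mathcal C}\Big(\tfrac12\max(\phi(\mathbf y),0)^2+O(\kappa\log\mathscr L)\Big)d\mathbf y.$$
By (5.1),
$$N(X)=2\,\mathfrak I_2\,\mathfrak S(1)X^3+O\big(\kappa(\log\mathscr L)^2X^3\big).$$
Since $\kappa(\log\mathscr L)^2\ll\mathscr L^{-\delta}$, this proves Theorem 1.1. ∎

## 6 Proof of Theorem 1.2

Let $r_Q(m)$ be the number of representations of $m$ by $Q$. The sign of $x_1$ is that of $F(\mathbf y)$, so
$$N_Q(X)=\sum_{\substack{|\mathbf y|\le X\\F(\mathbf y)\ne0}}\ \sum_{\substack{d\mid F(\mathbf y)\\Xe^{-\phi(\mathbf y)}\le d\le X}}r_Q\Big(\frac{|F(\mathbf y)|}d\Big).$$
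As $r_Q\ll\tau$, Lemma 2.5 allows us to restrict to $\mathbf y\in\mathcal Y$.

On each admissible cube $\mathcal C$, replace $\phi$ by its supremum or by its infimum. Since $r_Q\ge0$, this gives an upper and a lower bound. In both, $d$ runs over an interval $I_{\mathcal C}$ depending only on the cube. By (5.1), for either choice,
$$\sum_{\mathcal C}\ell(I_{\mathcal C})\operatorname{vol}\mathcal C=\mathfrak I_1X^3+O(X^3K^{-1/4}).\tag{6.1}$$

Let $h_q$ and $w_q$ be the class number and the number of units of $\mathbb Q(\sqrt{-q})$. For a suitable ideal class $\mathcal A$,
$$r_Q(m)=\frac{w_q}{h_q}\sum_\xi\overline{\xi(\mathcal A)}\,a_\xi(m),\qquad a_\xi(m):=\sum_{N\mathfrak a=m}\xi(\mathfrak a),$$
where $\xi$ runs over the characters of the class group. Each $a_\xi$ is multiplicative, and $|a_\xi|\le\tau$.

*The non-real characters.* If $p$ is inert, then $a_\xi(p)=0$. If $p$ splits, then $|a_\xi(p)|^2=2+a_{\xi^2}(p)$. As $\xi^2$ is nontrivial, $\sum_{p\le z}a_{\xi^2}(p)/p=O(1)$. The Cauchy–Schwarz inequality over the split primes gives
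$$\sum_{p\le z}\frac{|a_\xi(p)|}p\le\frac{\log\mathscr L}{\sqrt2}+O(1).$$
By Lemma 2.6 with $G=|a_\xi|$, these characters contribute at most $X^3\mathscr L^{-1+1/\sqrt2+o(1)}$.

*The real characters.* By genus theory, $a_\xi=\chi_1*\chi_2$, where $\chi_1$ and $\chi_2$ are real primitive characters of coprime conductors with $\chi_1\chi_2=\chi$. One of them equals $1$ exactly when $\xi$ is trivial.

Fix an even smooth $\psi\ge0$, supported in $[-1,1]$, with $\int\psi=1$. Put $\Psi(v):=\int_v^\infty\psi$, so that $\Psi(v)+\Psi(-v)=1$. Define
$$S(m;\chi_1,\chi_2,u):=\sum_{d'\mid m}\chi_1(d')\chi_2(m/d')\Psi(\log d'-u).$$
Then
$$a_\xi(m)=S\big(m;\chi_1,\chi_2,\tfrac12\log m\big)+S\big(m;\chi_2,\chi_1,\tfrac12\log m\big).$$

The derivative of $S(m;\chi_1,\chi_2,u)$ with respect to $u$ is $\Delta(m,\boldsymbol\chi,\psi,u)$. The pair $(\boldsymbol\chi,\psi)$ oscillates, because $\chi_1\overline{\chi_2}=\chi$. In our range, $\frac12\log m=\mathscr L+O(\log\mathscr L)$.

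Let $B$ be given by Theorem 4.1 for $A=20A_0$. By Theorem 3.1, we may replace $\frac12\log m$ by
$$u_0:=\mathscr L-B\log\mathscr L-1,$$
with a total error $O(X^3\mathscr L^{-1/1000}\log\mathscr L)$. For each ordered pair $(\chi_1,\chi_2)$, it remains to evaluate
$$\Sigma:=\sum_{\mathcal C}\ \sum_{\mathbf y\in\mathcal C\cap\mathcal Y}\ \sum_{\substack{dd'\mid F(\mathbf y)\\d\in I_{\mathcal C}}}\chi_1(d')\,\Psi(\log d'-u_0)\,\chi_2\Big(\frac{|F(\mathbf y)|}{dd'}\Big).$$
The weight $\Psi(\log d'-u_0)$ is an average of the functions $1_{d'\le D}$ with $e^{-2}X\mathscr L^{-B}\le D\le X\mathscr L^{-B}$.

Suppose first that $\chi_2=1$, so that $\chi_1=\chi$. Remove the condition $\mathbf y\in\mathcal Y$ by Lemma 2.5. Theorem 4.1, (2.4) and (6.1) then give
$$\Sigma=L(1,\chi)\,\mathfrak S(\chi)\,\mathfrak I_1X^3+O(X^3\mathscr L^{-\delta}).$$

Suppose now that $\chi_2\ne1$. Write $d=fn$ and $d'=f'n'$, where $(nn',q)=1$ and every prime factor of $ff'$ divides $q$. By (Y3), $ff'\le K^2$. We keep this restriction and remove the condition $\mathbf y\in\mathcal Y$.

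For each pair $(f,f')$, split the vectors $\mathbf y\in\mathcal C$ with $ff'\mid F(\mathbf y)$ into classes modulo $k:=qff'$. We have
$$\chi_2\Big(\frac{|F(\mathbf y)|}{dd'}\Big)=\chi_2\Big(\frac{|F(\mathbf y)|}{ff'}\Big)\chi_2(n)\chi_2(n').$$
The first factor on the right is constant on each class, since $F$ has constant sign on $\mathcal C$. We can therefore apply Theorem 4.1 in the variables $n,n'$. There are $O(K^{16})$ choices for the cube, the pair $(f,f')$ and the class, so the errors total $O(X^3/\mathscr L)$.

Each main term is $O(X^3)$ times
$$\sum_{\substack{fn\in I_{\mathcal C}\\(n,q)=1}}\ \sum_{n'}\chi_2(n)\chi(n')\Psi(\log(f'n')-u_0)\varrho(nn'),$$
and this sum is $O(X^{-1/10})$ by (2.5). Hence $\Sigma\ll X^3/\mathscr L$ in this case.

The only main term thus comes from the trivial character $\xi$ and the ordered pair $(\chi,1)$. We obtain
$$N_Q(X)=\frac{w_q}{h_q}L(1,\chi)\,\mathfrak S(\chi)\,\mathfrak I_1X^3+O(X^3\mathscr L^{-\delta}).$$
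The class number formula $w_qL(1,\chi)/h_q=2\pi/\sqrt q$ completes the proof. ∎

## References

[BaT] V. Batyrev and Y. Tschinkel, *Tamagawa numbers of polarized algebraic varieties*, Astérisque 251 (1998), 299–340.

[BBS] V. Blomer, J. Brüdern and P. Salberger, *On a certain senary cubic form*, Proc. London Math. Soc. 108 (2014), 911–964.

[BT1] R. de la Bretèche and G. Tenenbaum, *Oscillations localisées sur les diviseurs*, J. London Math. Soc. 85 (2012), 669–693.

[BT2] R. de la Bretèche and G. Tenenbaum, *Sur la conjecture de Manin pour certaines surfaces de Châtelet*, J. Inst. Math. Jussieu 12 (2013), 759–819.

[BMW] T. Browning, R. Munshi and V. Y. Wang, *Beyond the square-root barrier: cubic forms of Perazzo type*, arXiv:2604.19045.

[Da] S. Daniel, *On the divisor-sum problem for binary forms*, J. reine angew. Math. 507 (1999), 107–129.

[De] U. Derenthal, *Manin's conjecture for the chordal cubic fourfold*, arXiv:2504.16051.

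[FGK] K. Ford, B. Green and D. Koukoulopoulos, *Equal sums in random sets and the concentration of divisors*, Invent. Math. 232 (2023), 1027–1160.

[HT] R. R. Hall and G. Tenenbaum, *Divisors*, Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

[HB1] D. R. Heath-Brown, *A mean value estimate for real character sums*, Acta Arith. 72 (1995), 235–275.

[HB2] D. R. Heath-Brown, *The circle method and diagonal cubic forms*, Phil. Trans. R. Soc. Lond. A 356 (1998), 673–699.

[Ho1] C. Hooley, *On a new technique and its applications to the theory of numbers*, Proc. London Math. Soc. 38 (1979), 115–151.

[Ho2] C. Hooley, *On Hypothesis $K^*$ in Waring's problem*, in Sieve Methods, Exponential Sums, and their Applications in Number Theory, Cambridge University Press, 1997, 175–185.

[La] B. Landreau, *A new proof of a theorem of van der Corput*, Bull. London Math. Soc. 21 (1989), 366–368.

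[L1] A. Lartaux, *Sur la fonction Delta de Hooley associée à des caractères*, arXiv:2102.06252.

[L2] A. Lartaux, *Sur le nombre d'idéaux dont la norme est la valeur d'une forme binaire de degré 3*, arXiv:2102.06256.

[LWZ] J. Liu, J. Wu and Y. Zhao, *Manin's conjecture for a class of singular cubic hypersurfaces*, Int. Math. Res. Not. 2019, 2008–2043.

[NT] M. Nair and G. Tenenbaum, *Short sums of certain arithmetic functions*, Acta Math. 180 (1998), 119–144.

[Pe] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. 79 (1995), 101–218.

[Se] J.-P. Serre, *Lectures on the Mordell–Weil Theorem*, Vieweg, 1989.

[Sh] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. reine angew. Math. 313 (1980), 161–170.

[W1] V. Y. Wang, *Diagonal cubic forms and the large sieve*, arXiv:2108.03395.

[W2] V. Y. Wang, *Sums of cubes and the Ratios Conjectures*, arXiv:2108.03398.
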